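\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Spinc}{\operatorname{Spin}^{\mathrm c}}
\newcommand{\Ch}{\operatorname{Char}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\dmax}{d_{\max}}
\newcommand{\dmin}{d_{\min}}
\newcommand{\HMhat}{\widehat{HM}}
\newcommand{\HMbar}{\overline{HM}}

\begin{document}
\title{Definite pieces of four-manifolds split along L-spaces}
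\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a closed four-manifold with $b^+>1$ is split along an L-space $Y$, and that one side $X$ is negative definite with $b_1(X)=0$. We prove that the number of its mod~$2$ Seiberg--Witten basic classes is divisible by $2^{\lceil b_2(X)-6d\rceil}$, where $d$ is the largest correction term of $Y$. For minimal symplectic four-manifolds we prove that $b_2(X)\le 6d$, however $Y$ is embedded. This solves the boundedness problem for the definite pieces that L-spaces cut out of such manifolds. The constant $6$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $Z$ be a closed, oriented, smooth four-manifold with $b^+(Z)>1$. We say that $Z$ \emph{splits along} a rational homology sphere $Y$ if
\[
Z=X\cup_Y C,\qquad \partial X=Y=-\partial C.
\]
Suppose that $X$ is negative definite and $b_1(X)=0$. How large can $X$ be? When $Y=S^3$ the answer is classical. The intersection form of $X$ is diagonal~\cite{Donaldson}, so by the blow-up formula the basic classes of $Z$ come in families of size $2^{b_2(X)}$ \cite{FS,KMT}. If $Z$ is minimal and symplectic, then $b_2(X)=0$ \cite{Kotschick}. For other $Y$ the form need not be diagonal, and these arguments do not apply. In this paper we find what replaces them when $Y$ is an arbitrary L-space.

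Write $\dmax(Y)$ and $\dmin(Y)$ for the largest and the smallest of the Heegaard Floer correction terms $d(Y,\ft)$, $\ft\in\Spinc(Y)$. Call $\fs\in\Spinc(Z)$ a \emph{mod~$2$ basic class} if its Seiberg--Witten invariant $\SW_Z(\fs)$ is odd.

\begin{theorem}\label{thm:divisible}
Suppose that $b^+(Z)>1$, and that $Z=X\cup_YC$ splits along an L-space $Y$, where $X$ is negative definite and $b_1(X)=0$. If
\[
k=\lceil b_2(X)-6\,\dmax(Y)\rceil
\]
is positive, then for every $\fu\in\Spinc(C)$ the number of mod~$2$ basic classes of $Z$ that extend $\fu$ is divisible by $2^k$.
\end{theorem}

Thus a manifold with $N>0$ mod~$2$ basic classes satisfies $b_2(X)\le 6\,\dmax(Y)+\log_2N$. Our second main result removes the dependence on $N$ for minimal symplectic manifolds. The splitting is only assumed to be smooth.

\begin{theorem}\label{thm:minimal}
Let $Z$ be a minimal symplectic four-manifold with $b^+(Z)>1$ that splits along an L-space. Then one of the two sides is negative definite. Call that side $X$, and let $Y=\partial X$. Then:
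\begin{itemize}
\item[(a)] the map $H_1(Y)\to H_1(X)$ is surjective;
\item[(b)] $|c_1(Z)\cdot v|\le -v\cdot v-2$ for every non-torsion class $v\in H_2(X)$;
\item[(c)] $b_2(X)\le 6\,\dmax(Y)$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:finite}
Fix an L-space $Y$. The negative definite four-manifolds with boundary $Y$ that embed smoothly in some minimal symplectic four-manifold with $b^+>1$ have only finitely many intersection forms. The simply connected ones fall into finitely many homeomorphism types.
\end{cor}

There is also a version for cobordisms. It applies to contact structures that need not be fillable. Here $c^+(\xi)$ denotes the Ozsv\'ath--Szab\'o contact invariant.

\begin{theorem}\label{thm:Legendrian}
Let $(Y_0,\xi_0)$ be a contact rational homology sphere with $c^+(\xi_0)\ne0$. If Legendrian surgery on an $n$-component link in $(Y_0,\xi_0)$ yields an L-space $Y_1$, then
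\[
n\le 6\,\bigl(\dmax(Y_1)-\dmin(Y_0)\bigr).
\]
In particular, a contact L-space with nonzero contact invariant cannot be obtained from itself by Legendrian surgery on a nonempty link.
\end{theorem}

For lens spaces, the last statement is a theorem of Plamenevskaya~\cite{Plam}, which was strengthened by Etnyre and Roy~\cite{ER}.

\begin{rmk}
The constant $6$ cannot be lowered in any of the three theorems. For every $n\ge1$ there is even a splitting as in Theorem~\ref{thm:minimal}, along an irreducible L-space, with $b_2(X)=n=\lfloor 6\,\dmax(Y)\rfloor$. See Proposition~\ref{prop:examples}.
\end{rmk}

\subsection{The boundedness problem}
The problem is to bound the topology of a definite four-manifold in terms of its boundary, once blow-ups have been excluded. It has been studied from two sides.

The first is smooth. The inequalities of Fr\o yshov~\cite{Froyshov} and Ozsv\'ath--Szab\'o~\cite{OSabs} show that the characteristic covectors of the form of $X$ cannot be much shorter than those of a diagonal form. For unimodular forms, Elkies~\cite{Elkies2} asked whether such a condition bounds the rank of the non-diagonal part. Choe and Park~\cite{CP} proved that $Y$ bounds finitely many negative definite forms, up to diagonal summands, when $Y$ is spherical or bounds a positive definite four-manifold.

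The second is symplectic. Stipsicz~\cite{Stipsicz} showed that $2\chi+3\sigma$ is bounded below on the Stein fillings of a fixed contact manifold, and Li and Mak~\cite{LiMak} extended this to minimal symplectic fillings. This bounds $b_2(X)$ when $X$ is a negative definite minimal filling with $b_1(X)=0$. The bound depends on a choice of symplectic cap, and the method needs $Y$ to be of contact type. For a smoothly embedded L-space it was known that one side is negative definite; see Mukherjee~\cite{Mukherjee}. To our knowledge, no bound on the size of that side was known for general L-spaces.

Theorem~\ref{thm:minimal} gives such a bound, and the bound is sharp. We should be clear about what is left. We do not treat boundaries with reduced Floer homology, nor fillings that lie in no closed manifold with a basic class, and we do not address Elkies's question.

\subsection{Methodology}
All three theorems rest on one statement about lattices.

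\begin{definition}
Let $L$ be a positive definite integral lattice of rank $n$, with dual lattice $L^*$. Its set of \emph{characteristic covectors} is
\[
\Ch(L)=\{\chi\in L^*\mid \ip{\chi}{v}\equiv\ip vv \pmod 2\ \text{ for all } v\in L\}.
\]
A \emph{shell} is a set of the form $\{\psi\in\chi+2L\mid \ip\psi\psi=\rho\}$, where $\chi\in\Ch(L)$ and $\rho\in\R$. Put
\[
m(L)=\min_{\chi\in\Ch(L)}\ip\chi\chi,\qquad \nu(L)=\frac{3m(L)-n}{2}.
\]
\end{definition}

\begin{theorem}\label{thm:lattice}
If $\nu(L)>0$, then the cardinality of every shell of $L$ is divisible by $2^{\lceil\nu(L)\rceil}$. In particular, if some shell has exactly one element, then $m(L)\le n/3$.
\end{theorem}

For unimodular lattices this can be read off from the formula of Conway and Sloane~\cite{CS} for the theta series of the shadow, on which the work of Elkies~\cite{Elkies1,Elkies2} is based. That formula is not available for other determinants. Instead we attach a signed theta function to each class in $\Ch(L)/2L$. These functions transform together under the full modular group. Comparing them with the Dedekind eta function shows that they vanish to order at least $\nu(L)$ at the origin, and evaluating at a point of order two turns the vanishing into divisibility.

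The topology enters twice. The correction terms give $\nu(L)\ge b_2(X)-6\,\dmax(Y)$ for the lattice $L$ of $X$. The L-space condition shows that the mod~$2$ basic classes are a union of shells. This proves Theorem~\ref{thm:divisible}. In the other two theorems, we show that the canonical class is alone in its shell.

\subsection{Notations}
Manifolds are smooth, compact, connected and oriented. Singular homology has integer coefficients, and Floer homology has coefficients in $\F=\Z/2\Z$. An \emph{L-space} is a rational homology sphere with $HF_{\mathrm{red}}=0$. A symplectic four-manifold is \emph{minimal} if it contains no symplectic sphere of square $-1$. When the Seiberg--Witten moduli space of $\fs$ has expected dimension $2j\ge0$, we let $\SW_Z(\fs)$ be the value of $U^j$ on it; otherwise $\SW_Z(\fs)=0$. For a four-manifold $W$, a class $v\in H_2(W)$ and $\fs\in\Spinc(W)$, we write $\fs+v$ for the result of twisting $\fs$ by the Poincar\'e dual of $v$. It agrees with $\fs$ on $\partial W$.

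\subsection{Organization}
In Section~\ref{sec:theta} we prove Theorem~\ref{thm:lattice}. In Section~\ref{sec:Floer} we state the results from Floer homology that we need and apply them to splittings along L-spaces. Theorems~\ref{thm:divisible} and~\ref{thm:minimal} are proved in Sections~\ref{sec:divisible} and~\ref{sec:minimal}, and Theorem~\ref{thm:Legendrian} in Section~\ref{sec:Legendrian}. In Section~\ref{sec:examples} we show that the bounds are attained.

\section{Theta functions of characteristic covectors}\label{sec:theta}

Throughout this section, $L$ is a positive definite integral lattice of rank $n\ge1$, and $\delta=|L^*/L|$. We extend the pairing bilinearly to $L\otimes\C$. The set $\Ch(L)$ is a coset of $2L^*$, so it consists of $\delta$ classes modulo $2L$. Fix a set $R$ of representatives of these classes.

\subsection{The transformation law}
For $\chi\in\Ch(L)$, $\tau$ in the upper half plane, and $z\in L\otimes\C$, define
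\begin{equation}\label{eq:theta}
\Theta_\chi(\tau,z)=\sum_{v\in L}(-1)^{\ip vv}\exp\Bigl(\pi i\tau\ip{v+\tfrac\chi2}{v+\tfrac\chi2}+2\pi i\ip{v+\tfrac\chi2}{z}\Bigr).
\end{equation}
The series converges locally uniformly to a holomorphic function, which is not identically zero. The sign $(-1)^{\ip vv}=e^{\pi i\ip v\chi}$ is a character of $L$. Hence
\begin{equation}\label{eq:shift}
\Theta_{\chi+2u}=(-1)^{\ip uu}\,\Theta_\chi\qquad(u\in L).
\end{equation}

\begin{lemma}\label{lem:transform}
For $\chi\in R$ we have
\begin{align}
\Theta_\chi(\tau+1,z)&=e^{\pi i\ip\chi\chi/4}\,\Theta_\chi(\tau,z),\label{eq:T}\\
\Theta_\chi\Bigl(-\frac1\tau,\frac z\tau\Bigr)&=\Bigl(\frac\tau i\Bigr)^{n/2}e^{\pi i\ip zz/\tau}\sum_{\psi\in R}S_{\chi\psi}\,\Theta_\psi(\tau,z),\label{eq:S}
\end{align}
where $S_{\chi\psi}=\delta^{-1/2}e^{-\pi i\ip\chi\psi/2}$. The matrix $S$ is unitary.
\end{lemma}

\begin{proof}
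Equation~\eqref{eq:T} holds because $\ip vv+\ip v\chi$ is even. For~\eqref{eq:S}, write the left side as $\sum_{v\in L}f(v)$, where
\[
f(x)=e^{\pi i\ip x\chi}\exp\Bigl(-\frac{\pi i}\tau\ip{x+\tfrac\chi2}{x+\tfrac\chi2}+\frac{2\pi i}\tau\ip{x+\tfrac\chi2}{z}\Bigr).
\]
Let $y\in L^*$ and $\psi=\chi+2y$. Substituting $u=x+\chi/2$ and evaluating the Gaussian integral, we get
\begin{align*}
\int_{L\otimes\R}f(x)e^{2\pi i\ip xy}\,dx
&=e^{-\pi i\ip\chi\psi/2}\int_{L\otimes\R}\exp\Bigl(-\frac{\pi i}\tau\ip uu+2\pi i\ip{u}{\tfrac\psi2+\tfrac z\tau}\Bigr)du\\
&=e^{-\pi i\ip\chi\psi/2}\Bigl(\frac\tau i\Bigr)^{n/2}\exp\Bigl(\pi i\tau\ip{\tfrac\psi2+\tfrac z\tau}{\tfrac\psi2+\tfrac z\tau}\Bigr).
\end{align*}
As $y$ runs over $L^*$, the covector $\psi$ runs over $\Ch(L)$. By Poisson summation, the left side of~\eqref{eq:S} equals
\[
\delta^{-1/2}\Bigl(\frac\tau i\Bigr)^{n/2}e^{\pi i\ip zz/\tau}\sum_{\psi\in\Ch(L)}e^{-\pi i\ip\chi\psi/2}\exp\Bigl(\frac{\pi i\tau}4\ip\psi\psi+\pi i\ip\psi z\Bigr).
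\]
Replacing $\psi$ by $\psi+2v$, with $v\in L$, multiplies $e^{-\pi i\ip\chi\psi/2}$ by $(-1)^{\ip vv}$. Grouping the terms by their class modulo $2L$ now gives~\eqref{eq:S}.

Finally, let $\chi,\chi'\in R$, write $\chi-\chi'=2a$ with $a\in L^*$, and fix $\psi_0\in R$. Then
\[
\sum_{\psi\in R}S_{\chi\psi}\overline{S_{\chi'\psi}}=\delta^{-1}e^{-\pi i\ip a{\psi_0}}\sum_{b\in L^*/L}e^{-2\pi i\ip ab}.
\]
This is $1$ if $\chi=\chi'$. Otherwise $a\notin L$, so we are summing a nontrivial character, and the result is $0$.
\end{proof}

\subsection{The order of vanishing}
It is a standard principle that the lowest Taylor coefficient of a Jacobi form is a modular form \cite[\S3]{EZ}. We apply it to all the $\Theta_\chi$ at once.

\begin{prop}\label{prop:order}
For every $\chi\in\Ch(L)$ and every $\tau$, the function $\Theta_\chi(\tau,\cdot)$ vanishes to order at least $\nu(L)$ at $z=0$.
\end{prop}

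\begin{proof}
By~\eqref{eq:shift} it suffices to treat $\chi\in R$. Let $P_{\chi,j}(\tau,z)$ be the part of the Taylor series of $\Theta_\chi(\tau,\cdot)$ that is homogeneous of degree $j$ in $z$. Let $r\ge0$ be the smallest integer such that $P_{\chi,r}\not\equiv0$ for some $\chi\in R$. We must show that $r\ge\nu(L)$. Choose $z_0$ so that the holomorphic functions
\[
f_\chi(\tau)=P_{\chi,r}(\tau,z_0),\qquad\chi\in R,
\]
are not all identically zero.

No $\Theta_\psi$ has terms of degree less than $r$. So the factor $e^{\pi i\ip zz/\tau}$ does not affect the terms of degree $r$ in~\eqref{eq:S}, and
\[
\tau^{-r}f_\chi(-1/\tau)=(\tau/i)^{n/2}\sum_{\psi\in R}S_{\chi\psi}f_\psi(\tau).
\]
Put $\Phi=\sum_{\chi\in R}|f_\chi|^2$. Since $S$ is unitary, $\Phi(-1/\tau)=|\tau|^{n+2r}\Phi(\tau)$. By~\eqref{eq:T}, $\Phi(\tau+1)=\Phi(\tau)$. The Dedekind eta function has no zeros in the upper half plane, and satisfies $|\eta(\tau+1)|=|\eta(\tau)|$ and $|\eta(-1/\tau)|^2=|\tau|\,|\eta(\tau)|^2$. Therefore
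\[
G(\tau)=\sum_{\chi\in R}\left|\frac{f_\chi(\tau)}{\eta(\tau)^{n+2r}}\right|^2
\]
is invariant under $SL_2(\Z)$. It is also subharmonic, nonnegative, and not identically zero.

Let $y=\operatorname{Im}\tau$ tend to infinity. By~\eqref{eq:theta} we have $f_\chi(\tau)=O(e^{-\pi y\,m(L)/4})$, while $|\eta(\tau)|\sim e^{-\pi y/12}$. Both estimates are uniform in $\operatorname{Re}\tau$, and they give
\[
G(\tau)=O\bigl(e^{-\pi y(3m(L)-n-2r)/6}\bigr)=O\bigl(e^{-\pi y(\nu(L)-r)/3}\bigr).
\]
Suppose that $r<\nu(L)$. Then $G$ tends to $0$ at the cusp, so it attains a positive maximum on the standard fundamental domain. By invariance, this is its maximum on the whole upper half plane. The maximum principle makes $G$ a positive constant, a contradiction.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:lattice}}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $k=\lceil\nu(L)\rceil>0$, and fix $\chi\in\Ch(L)$. For each $\rho$, let $V_\rho$ be the finite set of $v\in L$ with $\ip{\chi+2v}{\chi+2v}=\rho$. Then
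\[
\Theta_\chi(\tau,z)=e^{\pi i\ip\chi z}\sum_\rho e^{\pi i\tau\rho/4}A_\rho(z),\qquad
A_\rho(z)=\sum_{v\in V_\rho}(-1)^{\ip vv}e^{2\pi i\ip vz}.
\]
By Proposition~\ref{prop:order} and the uniqueness of Fourier expansions in $\tau$, each $A_\rho$ vanishes to order at least $k$ at $z=0$.

Choose a basis $e_1,\dots,e_n$ of $L$, and put $t_j=e^{2\pi i\ip{e_j}z}$. The functions $t_j-1$ are local coordinates at $z=0$, and $A_\rho$ is a Laurent polynomial in $t_1,\dots,t_n$ with integer coefficients. Choose a monomial $M$ in the $t_j$ such that $MA_\rho$ is a polynomial. Expanding about $(1,\dots,1)$, we can write
\begin{equation}\label{eq:expand}
MA_\rho=\sum_{\alpha_1+\dots+\alpha_n\ge k}c_\alpha\,(t_1-1)^{\alpha_1}\cdots(t_n-1)^{\alpha_n},\qquad c_\alpha\in\Z.
\end{equation}
Now substitute $t_j=(-1)^{\ip{e_j}{e_j}}$. The monomial $e^{2\pi i\ip vz}$ becomes $(-1)^{\ip vv}$, so the left side of~\eqref{eq:expand} becomes $\pm|V_\rho|$. On the right side, each $t_j-1$ becomes $0$ or $-2$. Hence $2^k$ divides $|V_\rho|$, which is the cardinality of the corresponding shell.

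If some shell has exactly one element, it follows that $\nu(L)\le0$; that is, $m(L)\le n/3$.
\end{proof}

In rank zero we have $m(L)=\nu(L)=0$, and Theorem~\ref{thm:lattice} holds trivially.

\section{Input from Floer homology}\label{sec:Floer}

\subsection{Correction terms}
Let $W$ be a negative definite four-manifold whose boundary components are rational homology spheres. Let $L(W)$ be the lattice $H_2(W)/\mathrm{Tors}$ with the pairing $\ip uv=-u\cdot v$, and write $\bar v$ for the image of $v\in H_2(W)$. For $\fs\in\Spinc(W)$, define $\chi(\fs)\in\Ch(L(W))$ by $\ip{\chi(\fs)}{\bar v}=-c_1(\fs)\cdot v$. Then
\begin{equation}\label{eq:dictionary}
c_1(\fs)^2=-\ip{\chi(\fs)}{\chi(\fs)},\qquad\chi(\fs+v)=\chi(\fs)+2\bar v.
\end{equation}
In particular $c_1(\fs+v)^2-c_1(\fs)^2\in8\Z$. Since $H^2(W)\to L(W)^*$ is surjective, every characteristic covector has the form $\chi(\fs)$.

\begin{theorem}[Ozsv\'ath--Szab\'o {\cite[Theorem~9.6 and its proof]{OSabs}}]\label{thm:OS}
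Let $W\colon Y_0\to Y_1$ be a negative definite cobordism between rational homology spheres, with $b_1(W)=0$. For every $\fs\in\Spinc(W)$, the map $F^\infty_{W,\fs}$ is an isomorphism of degree $(c_1(\fs)^2+b_2(W))/4$, and
\[
c_1(\fs)^2+b_2(W)\le4\bigl(d(Y_1,\fs|_{Y_1})-d(Y_0,\fs|_{Y_0})\bigr).
\]
\end{theorem}

\begin{lemma}\label{lem:nu}
For $W$ as in Theorem~\ref{thm:OS},
\[
\nu(L(W))\ge b_2(W)-6\bigl(\dmax(Y_1)-\dmin(Y_0)\bigr).
\]
In particular, if $X$ is negative definite with $b_1(X)=0$ and its boundary $Y$ is a rational homology sphere, then $\nu(L(X))\ge b_2(X)-6\,\dmax(Y)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:OS} and~\eqref{eq:dictionary}, we have
\[
m(L(W))\ge b_2(W)-4\bigl(\dmax(Y_1)-\dmin(Y_0)\bigr).
\]
Substitute this into the definition of $\nu$. For the second statement, remove a ball from $X$.
\end{proof}

\subsection{Gluing along an L-space}
We use the monopole Floer homology of Kronheimer and Mrowka~\cite{KM}. Let $Y$ be a rational homology sphere, and let $\ft\in\Spinc(Y)$. The module $\HMbar(Y,\ft)$ is isomorphic to $\F[U^{-1},U]]$, where $U$ has degree $-2$. There is a homogeneous module map
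\[
p_*\colon\HMhat(Y,\ft)\to\HMbar(Y,\ft)
\]
that commutes with cobordism maps. Its kernel is the reduced group. For an L-space the reduced group is zero, by the isomorphism with Heegaard Floer homology~\cite{KLT}.

Suppose that $Z=X\cup_YC$ splits along $Y$. Since $H^1(Y)=0$, a $\Spinc$ structure on $Z$ is determined by its restrictions to $X$ and $C$. For $\fs\in\Spinc(Z)$ with $\fs|_Y=\ft$, let $\psi(\fs)\in\HMhat(Y,\ft)$ be the image of $1\in\HMhat(S^3)=\F[[U]]$ under the map induced by $(X\setminus B^4,\fs|_X)$. We need the following facts from \cite[\S\S3.4--3.6, \S27 and \S39.1]{KM}; see also \cite{KMOS,Lin}.
\begin{itemize}
\item[(M1)] If $b^+(X)>0$ and $b^+(C)>0$, then $\SW_Z(\fs)$ is given modulo $2$ by pairing an element of the reduced group of $(Y,\ft)$ with an element of its dual.
\item[(M2)] Suppose that $b^+(C)>1$, and let $\fu\in\Spinc(C)$ extend $\ft$. There is a linear map $\varphi_{\fu}\colon\HMhat(Y,\ft)\to\F$ such that
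\[
\SW_Z(\fs)\equiv\varphi_{\fu}(U^j\psi(\fs))\pmod2
\]
for every $\fs$ that extends $\fu$ and has expected dimension $2j\ge0$.
\item[(M3)] If $b_1(X)=b^+(X)=0$, then $(X\setminus B^4,\fs|_X)$ induces an isomorphism on $\HMbar$, of degree $(c_1(\fs|_X)^2+b_2(X))/4$.
\end{itemize}

The next lemma is the usual mechanism behind blow-up and rational blow-down formulas; compare \cite{FS,Michalogiorgaki}.

\begin{lemma}\label{lem:gluing}
Let $Z=X\cup_YC$ be as in Theorem~\ref{thm:divisible}, and let $\fs$ be a mod~$2$ basic class. If $v\in H_2(X)$ and
\[
c_1\bigl((\fs+v)|_X\bigr)^2\ge c_1(\fs|_X)^2,
\]
then $\fs+v$ is a mod~$2$ basic class.
\end{lemma}

\begin{proof}
The structures $\fs$ and $\fs'=\fs+v$ have the same restriction $\fu$ to $C$, and the same restriction $\ft$ to $Y$. Write $c_1(\fs'|_X)^2-c_1(\fs|_X)^2=8l$, where $l\ge0$ is an integer. By (M3), $p_*\psi(\fs)$ and $p_*\psi(\fs')$ are nonzero homogeneous elements of $\HMbar(Y,\ft)$, and the degree of the second exceeds that of the first by $2l$. So $p_*\psi(\fs)=U^lp_*\psi(\fs')$. As $p_*$ is injective,
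\[
\psi(\fs)=U^l\psi(\fs').
\]
If $\fs$ has expected dimension $2j$, then $\fs'$ has expected dimension $2j+2l$. We have $b^+(C)=b^+(Z)>1$, so (M2) gives
\[
\SW_Z(\fs')\equiv\varphi_{\fu}(U^{j+l}\psi(\fs'))=\varphi_{\fu}(U^{j}\psi(\fs))\equiv\SW_Z(\fs)\pmod2.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:divisible}}\label{sec:divisible}

\begin{proof}[Proof of Theorem~\ref{thm:divisible}]
We may assume that $\fu$ has an extension $\fs\in\Spinc(Z)$. Consider the exact sequence
\[
H^1(C)\to H^2(Z,C)\to H^2(Z)\to H^2(C).
\]
The first map factors through $H^1(Y)=0$, and $H^2(Z,C)\cong H^2(X,Y)\cong H_2(X)$. Therefore $v\mapsto\fs+v$ is a bijection from $H_2(X)$ onto the set of extensions of $\fu$. Let
\[
B=\{v\in H_2(X)\mid\fs+v\text{ is a mod~$2$ basic class}\}.
\]
This set is finite, since $Z$ has finitely many basic classes.

Let $L=L(X)$ and $\chi=\chi(\fs|_X)$. By Lemma~\ref{lem:gluing} and~\eqref{eq:dictionary}, whether $v$ lies in $B$ depends only on the norm of $\chi+2\bar v$. So $B$ is the preimage of a disjoint union of shells under the map
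\[
H_2(X)\to\chi+2L,\qquad v\mapsto\chi+2\bar v.
\]
All fibers of this map have the same size. By Lemma~\ref{lem:nu} we have $\lceil\nu(L)\rceil\ge k$, so by Theorem~\ref{thm:lattice} the cardinality of each shell is divisible by $2^k$. Hence $2^k$ divides $|B|$.
\end{proof}

\begin{rmk}
The proof gives more than a count. Each function $A_\rho$ of Section~\ref{sec:theta} vanishes to order at least $k$, so
\[
\sum_{v\in B}(-1)^{v\cdot v}\bigl(c_1(\fs+v)\cdot h\bigr)^j=0\qquad\text{for all }h\in H_2(Z;\R)\text{ and }0\le j<k.
\]
These identities have the same form as the superconformal simple type condition of Mari\~no, Moore and Peradze~\cite{MMP}.
\end{rmk}

\section{Proof of Theorem~\ref{thm:minimal}}\label{sec:minimal}

\subsection{Holomorphic curves}
We use two results of Taubes.

\begin{theorem}[Taubes \cite{Taubes1,Taubes2}]\label{thm:Taubes}
Let $(Z,\omega)$ be a closed symplectic four-manifold with $b^+(Z)>1$, and let $\fs_\omega$ be its canonical $\Spinc$ structure.
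\begin{itemize}
\item[(1)] $\SW_Z(\fs_\omega)=\pm1$.
\item[(2)] Suppose that $v\in H_2(Z)$ is nonzero and $\SW_Z(\fs_\omega+v)\ne0$. For every compatible almost complex structure $J$, we can write $v=\sum m_i[\Sigma_i]$, where the $m_i$ are positive integers and the $\Sigma_i$ are distinct, irreducible, closed $J$-holomorphic curves.
\end{itemize}
\end{theorem}

The following consequence is well known. We include the short proof.

\begin{lemma}\label{lem:nonnegative}
If $Z$ is minimal in Theorem~\ref{thm:Taubes} and $\SW_Z(\fs_\omega+v)\ne0$, then $v\cdot v\ge0$.
\end{lemma}

\begin{proof}
Choose $J$ generic, so that every simple $J$-holomorphic curve has nonnegative index \cite[Chapter~2]{Wendl}. That is, if $\Sigma$ has geometric genus $g$, then $c_1(Z)\cdot[\Sigma]+g-1\ge0$. Suppose that $v\cdot v<0$, and write $v=\sum m_i[\Sigma_i]$ as in Theorem~\ref{thm:Taubes}. Distinct curves intersect nonnegatively, so some $\Sigma=\Sigma_i$ has negative square. The adjunction formula gives
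\[
[\Sigma]\cdot[\Sigma]=c_1(Z)\cdot[\Sigma]+2g-2+2\kappa\ge g-1+2\kappa,
\]
where $\kappa$ is a nonnegative integer that vanishes only if $\Sigma$ is embedded. Hence $g=\kappa=0$ and $[\Sigma]\cdot[\Sigma]=-1$. This contradicts minimality.
\end{proof}

\subsection{The definite side}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
By (M1) and Theorem~\ref{thm:Taubes}(1), a closed symplectic four-manifold cannot split along an L-space with $b^+>0$ on both sides. So one side $X$ has $b^+(X)=0$. Its intersection form is nondegenerate, because $Y$ is a rational homology sphere. Thus $X$ is negative definite, and the other side $C$ has $b^+(C)=b^+(Z)>1$.

(a) We use the covering argument of~\cite{KMT}. If $H_1(Y)\to H_1(X)$ is not surjective, then for some prime $p$ there is a surjection $H_1(X)\to\Z/p\Z$ that vanishes on $H_1(Y)$. It extends by zero over $H_1(C)$, and so defines a connected $p$-fold cover $\widetilde Z$ of $Z$. This cover is symplectic, and is obtained from a connected cover of $X$ by attaching $p$ copies of $C$. Split $\widetilde Z$ along the boundary of one copy. Each side contains a copy of $C$, so each side has $b^+>0$. This contradicts the previous paragraph.

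(b) By (a) we have $b_1(X)=0$, so Lemma~\ref{lem:gluing} applies to the mod~$2$ basic class $\fs_\omega$. Let $\chi=\chi(\fs_\omega|_X)$, and let $v\in H_2(X)$ be non-torsion. Then $v\cdot v<0$, so $\SW_Z(\fs_\omega+v)=0$ by Lemma~\ref{lem:nonnegative}. Lemma~\ref{lem:gluing} and~\eqref{eq:dictionary} now give
\begin{equation}\label{eq:unique}
\ip{\chi+2\bar v}{\chi+2\bar v}>\ip\chi\chi.
\end{equation}
Applying this to $\pm v$, we see that the even integers $\ip{\bar v}{\bar v}\pm\ip\chi{\bar v}$ are both positive. So both are at least $2$, which is (b).

(c) By~\eqref{eq:unique}, the set $\{\chi\}$ is a shell of $L(X)$. Theorem~\ref{thm:lattice} gives $\nu(L(X))\le0$, and Lemma~\ref{lem:nu} gives $b_2(X)\le6\,\dmax(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
The rank of $L(X)$ is at most $6\,\dmax(Y)$, and its determinant divides $|H_1(Y)|$. There are finitely many integral lattices of given rank and nonzero determinant \cite[Chapter~9]{Cassels}. By Boyer~\cite{Boyer}, there are finitely many homeomorphism types of simply connected four-manifolds with given boundary and intersection form.
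\end{proof}

\section{Legendrian surgeries between L-spaces}\label{sec:Legendrian}

Suppose that $(Y_1,\xi_1)$ is obtained from $(Y_0,\xi_0)$ by Legendrian surgery on a link. Let $W$ be the two-handle cobordism, and let $\fk$ be its canonical $\Spinc$ structure. Turning $W$ around gives a cobordism from $-Y_1$ to $-Y_0$ with the same intersection form. Ghiggini \cite[\S2]{Ghiggini} proved that the induced maps satisfy
\begin{equation}\label{eq:Ghiggini}
F^+_{W,\fs}(c^+(\xi_1))=\begin{cases}c^+(\xi_0),&\fs=\fk,\\0,&\fs\ne\fk.\end{cases}
\end{equation}
This takes the place of Lemma~\ref{lem:nonnegative}.

\begin{proof}[Proof of Theorem~\ref{thm:Legendrian}]
Since $Y_0$ is a rational homology sphere, $b_1(W)=0$ and $b_2(W)=n$. By~\eqref{eq:Ghiggini}, the homogeneous element $c^+(\xi_1)$ is nonzero. As $-Y_1$ is an L-space, $c^+(\xi_1)$ is the image of a nonzero homogeneous element $x\in HF^\infty(-Y_1,\fk|_{Y_1})$. Then $F^\infty_{W,\fk}(x)$ maps to $c^+(\xi_0)\ne0$. A cobordism with $b^+>0$ induces the zero map on $HF^\infty$ \cite[Lemma~8.2]{OStri}, so $W$ is negative definite.

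Let $v\in H_2(W)$ be non-torsion, and put $\fs=\fk+v$, so that $\fs\ne\fk$. Suppose that $c_1(\fs)^2-c_1(\fk)^2=8l\ge0$. By Theorem~\ref{thm:OS}, both $F^\infty_{W,\fk}(x)$ and $F^\infty_{W,\fs}(x)$ are nonzero homogeneous elements of $HF^\infty(-Y_0,\fk|_{Y_0})\cong\F[U,U^{-1}]$. Comparing degrees, we get
\[
F^\infty_{W,\fk}(x)=U^lF^\infty_{W,\fs}(x).
\]
Passing to $HF^+$ and using~\eqref{eq:Ghiggini}, we find $c^+(\xi_0)=U^lF^+_{W,\fs}(c^+(\xi_1))=0$, a contradiction.

Therefore $\{\chi(\fk)\}$ is a shell of $L(W)$. By Theorem~\ref{thm:lattice} we have $\nu(L(W))\le0$, and the inequality follows from Lemma~\ref{lem:nu}.

Now suppose that a contact L-space $(Y,\xi)$ with $c^+(\xi)\ne0$ is obtained from itself by Legendrian surgery on $n$ components. Repeat the surgery $N$ times. After a Legendrian isotopy at each step, the result is a single Legendrian surgery on a link with $Nn$ components. Hence $Nn\le6(\dmax(Y)-\dmin(Y))$ for every $N$, and $n=0$.
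\end{proof}

\section{The bounds are attained}\label{sec:examples}

We orient $L(3,1)$ as the boundary of the disk bundle $D$ over $S^2$ with Euler number $-3$.

\begin{prop}\label{prop:examples}
\begin{itemize}
\item[(1)] For all $a\ge1$ and $b\ge0$, there is a splitting as in Theorem~\ref{thm:divisible} with $b_2(X)=a+b$ and $6\,\dmax(Y)=a$, such that some $\fu\in\Spinc(C)$ extends to exactly $2^b$ mod~$2$ basic classes. When $b=0$, the manifold $Z$ is minimal and symplectic.
\item[(2)] For every $n\ge1$, there is a splitting as in Theorem~\ref{thm:minimal} with $Y$ irreducible and $b_2(X)=n=\lfloor6\,\dmax(Y)\rfloor$.
\item[(3)] For every $n\ge1$, equality can hold in Theorem~\ref{thm:Legendrian}.
\end{itemize}
\end{prop}

\begin{proof}
By Lisca and Mati\'c~\cite{LM}, every Stein domain of complex dimension two embeds holomorphically in a minimal projective surface of general type with $b^+>1$. The only basic classes of such a surface are the canonical $\Spinc$ structure and its conjugate, and their invariants are $\pm1$ \cite[Chapter~7]{Morgan}.

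(1) Two $\Spinc$ structures on $D$ agree on $L(3,1)$ exactly when the values of $c_1$ on the zero section agree modulo $6$. The correction terms for the values $1,-1,3$ are $\frac16,\frac16,-\frac12$. Let $X_a$ be the boundary sum of $a$ copies of $D$. Its boundary $Y=\#^aL(3,1)$ is an L-space, and $\dmax(Y)=a/6$ by additivity \cite[Theorem~4.3]{OSabs}.

Attaching Stein handles along a split link of $a$ Legendrian unknots with $\mathrm{tb}=-2$ makes $X_a$ a Stein domain, in which $c_1$ takes the value $\pm1$ on each zero section. Embed $X_a$ in a surface $Z_a$ as above. The two basic classes of $Z_a$ have different restrictions to $Y$. Blow up $b$ points in the interior of $X_a$, and let $X\subset Z$ be the result. By the blow-up formula~\cite{FS}, exactly $2^b$ basic classes of $Z$ agree with the canonical structure on $C$, and their invariants are $\pm1$.

(2) Let $X$ be the plumbing of spheres along the star-shaped tree with a central vertex of weight $-(n+1)$ and $n-1$ leaves of weight $-3$. Its boundary $Y$ is a Seifert fibered rational homology sphere over $S^2$, so it is irreducible. The tree is negative definite with no bad vertex. By \cite[Corollary~1.5 and Lemma~2.6]{OSplumb}, $Y$ is an L-space and
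\[
4\,\dmax(Y)=n-m(L(X)).
\]
The leaves give pairwise orthogonal vectors $x_1,\dots,x_{n-1}\in L(X)$ of norm $3$. A characteristic covector $\chi$ pairs oddly with each of them, so
\[
\ip\chi\chi\ge\sum_{j=1}^{n-1}\frac{\ip\chi{x_j}^2}3\ge\frac{n-1}3.
\]
It follows that $6\,\dmax(Y)\le n+\frac12$. All weights are at most $-2$, so $X$ is a Stein domain, and it embeds in a minimal surface as above. By Theorem~\ref{thm:minimal}, $n\le6\,\dmax(Y)$. Hence $n=\lfloor6\,\dmax(Y)\rfloor$.

(3) Take the Legendrian surgery from the standard contact $S^3$ to $\#^nL(3,1)$ described in (1).
\end{proof}

\end{document}
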